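# Excited random walks beyond the line: Pólya's theorem on $\mathbb Z^d$ and the complete phase diagram on strips

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a balanced, uniformly elliptic excited random walk in a stationary ergodic cookie environment is recurrent in dimension two. In higher dimensions it is transient and converges to Brownian motion. This answers a question of Kosygina and Zerner. For cookies of arbitrary signs, we prove that any nonzero mean total drift makes the walk transient on $\mathbb Z^d$, $d\ge2$. On strips we determine the recurrence and ballisticity thresholds and the limit law in every regime, which solves the strip problems posed by Dolgopyat and Kosygina.

## 1. Introduction

A cookie environment $\omega$ assigns a transition law $\omega_v(j,\cdot)$, called a cookie, to each vertex $v$ and each $j\ge1$. The excited random walk (ERW) uses $\omega_v(j,\cdot)$ on its $j$-th visit to $v$. We write $P$ for the law averaged over $\omega$. The walk is *recurrent* if it a.s. visits every vertex infinitely often, and *transient* if it a.s. visits every vertex finitely often.

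For nearest-neighbour ERW on $\mathbb Z$ with boundedly many i.i.d. cookies per site, the phase diagram and limit laws are known [Z1, BS, KZ1, KM, DK]. For cookies of both signs, this theory rests on a branching process that is available only on trees. Dolgopyat and Kosygina [DK] list as open problems the extensions to strips and to $\mathbb Z^d$, and the boundary case on strips. We replace the branching process by the abelian property of the walk.

### 1.1 Balanced walks on $\mathbb Z^d$

Here cookies are laws of steps $z\in\mathbb Z^d$ with $|z|\le R$. A cookie $\mu$ is *balanced* if it has mean zero. It is *$\kappa$-elliptic* if $\sum_z\mu(z)(z\cdot\ell)^2\ge\kappa|\ell|^2$ for all $\ell\in\mathbb R^d$. Consider two conditions, with $\kappa>0$.

- **(E1)** All cookies are $\kappa$-elliptic.
- **(E2)** All cookies are nearest-neighbour, and all but the first $M$ at each site are $\kappa$-elliptic.

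Call $\omega$ *irreducible* if the edges $v\to v+z$ with $\sum_j\omega_v(j,z)=\infty$ form a strongly connected graph. For balanced nearest-neighbour cookies this follows from either condition.

**Theorem 1.** *Let $\omega$ be a stationary ergodic environment of balanced cookies on $\mathbb Z^d$.*

*(a) If $d=2$, $\omega$ is a.s. irreducible, and (E1) or (E2) holds, then the walk is recurrent.*

*(b) If $d\ge3$ and (E1) holds, then the expected number of visits to any site is at most $C(d,\kappa,R)$. In particular, the walk is transient.*

*(c) If in (b) the steps are nearest-neighbour, then $X_{\lfloor nt\rfloor}/\sqrt n$ converges in law to a Brownian motion with deterministic nondegenerate covariance. Moreover, $|\{X_0,\dots,X_n\}|/n$ converges in probability to a positive constant.*

The number of cookies per site may be infinite. Parts (a) and (b) answer the question on uniformly elliptic balanced ERW in [KZ2, Remark and Problem 3.22]. The previous results are as follows.

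- The case where cookies do not depend on $j$ is the classical theory of balanced random environments [La, Zei].
- Peres, Popov and Sousi [PPS] proved transience in $d\ge3$ when only two step laws are used, or under a trace condition. Their recurrent examples show that stationarity cannot be dropped.
- In the plane, Qin [Q1] recently proved recurrence when the total cookie strength per site is below an explicit constant, without assuming stationarity. This includes the walk $M(2,1,2)$, which (a) also covers.
- Transience of particular degenerate one-cookie walks is proved in [BKS, Q2, PQ] and the references there.

### 1.2 Cookies of arbitrary sign on $\mathbb Z^d$

**Theorem 2.** *Let $d\ge2$. Let $\omega$ be stationary, ergodic and nearest-neighbour, with $\omega_v(j,\cdot)$ uniform for $j>M$. If*
$$\delta:=E\sum_{j\le M}\sum_z z\,\omega_0(j,z)\ne0,$$
*then the walk is transient.*

The general transience criteria of [BW, Z2, MPRV] require every cookie to have nonnegative drift in a common direction, and they give directional transience. Theorem 2 needs no sign condition, independence or ellipticity. It makes no claim about direction.

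### 1.3 Strips

Let $F$ be a finite set, and let $C_x=\{x\}\times F$ be the columns of $\mathbb Z\times F$. All jumps change the column by at most one.

Fix a shift-invariant irreducible kernel $p$ such that each column is strongly connected by the $p$-positive jumps inside it. Let $\pi$ be the invariant probability of the induced chain on $F$, extended periodically. Assume that the mean horizontal drift under $\pi$ is zero. Then there is a $p$-harmonic function $h(x,a)=x+\chi(a)$. Put
$$\sigma_v^2=\sum_wp(v,w)(h(w)-h(v))^2,\qquad \sigma^2=\sum_{v\in C_0}\pi(v)\sigma_v^2 .$$

We assume that the environments of different columns are i.i.d. and that $\omega_v(j,\cdot)=p(v,\cdot)$ for $j>M$. We also assume weak ellipticity: with positive probability, $\omega_v(j,w)>0$ whenever $v\in C_0$, $j\le M$ and $p(v,w)>0$. Define
$$\delta=E\sum_{v\in C_0}\sum_{j\le M}\sum_w\omega_v(j,w)(h(w)-h(v)).$$
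By reflection we may take $\delta\ge0$. On strips, $X_n$ denotes the column of the walk, $X_0=0$, and $T_x$ is the hitting time of $C_x$. Let $B$ be a standard Brownian motion.

**Theorem 3.** *The walk is recurrent if $\delta\le1$, and $X_n\to+\infty$ a.s. if $\delta>1$. In the latter case $X_n/n$ converges a.s. to a constant $\mathsf v$, and $\mathsf v>0$ if and only if $\delta>2$. Furthermore:*

*(a) If $\delta<1$, then $X_{\lfloor nt\rfloor}/(\sigma\sqrt n)$ converges in law to the solution of $Y_t=B_t+\delta\sup_{s\le t}Y_s-\delta\inf_{s\le t}Y_s$.*

*(b) If $\delta=1$, then $2X_{\lfloor nt\rfloor}/(\sigma\sqrt n\log n)$ converges in law to $\sup_{s\le t}B_s$.*

*(c) If $1<\delta<2$, then $X_{\lfloor nt\rfloor}/n^{\delta/2}$ converges in law to the inverse of a $\delta/2$-stable subordinator.*

*(d) If $\delta=2$, then $X_n\log n/n$ converges in probability to a positive constant. For suitable $a_n$, $(T_n-a_n)/n$ has a totally skewed $1$-stable limit.*

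*(e) If $2<\delta<4$, then $(X_n-\mathsf vn)/n^{2/\delta}$ has a totally skewed $\delta/2$-stable limit.*

*(f) If $\delta\ge4$, then $X_n-\mathsf vn$ has a nondegenerate Gaussian limit on scale $\sqrt{n\log n}$ when $\delta=4$, and on scale $\sqrt n$ when $\delta>4$.*

*In (a)–(c) the processes converge in the locally uniform topology.*

On strips, the recurrence criterion [Z2] and part (a) [Do] were known for nonnegative cookies. To my knowledge, the ballisticity threshold and (b)–(f) are new even in that case. Part (b) also identifies the constant left undetermined in [DK]: on $\mathbb Z$ it is $D=1/2$.

The theorem covers ERW on $\mathbb Z$ with bounded jumps and a centred background law whose support generates $\mathbb Z$. Take long blocks of consecutive sites as columns; then $\delta$ is the mean total drift per site. So the conjecture of Davis and Peterson [DP], that the speed is positive exactly when $\delta>2$, holds for bounded jumps under our ellipticity assumption. Special cases were treated in [CHN, Ng].

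We do not obtain limit laws for unbalanced walks on $\mathbb Z^d$, $d\ge2$, and we do not classify them when $\delta=0$. The fully degenerate planar walk of [BKS] is not covered either.

Throughout, $c$ and $C$ are positive constants that may change from line to line.

## 2. Cycle popping and a Green function identity

Given $\omega$, draw independent *arrows* $\xi_v(j)$, where $\xi_v(j)$ is the vertex to which the walk jumps on its $j$-th departure from $v$. The walks from all starting points are functions of these same stacks of arrows. If $\omega$ is stationary and ergodic, so is $(\omega,\xi)$, because the arrows can be generated from an independent i.i.d. field.

In all our settings, a.s. every finite nonempty set $A$ contains a vertex with infinitely many arrows leading out of $A$. For balanced cookies, take an extreme point of $A$: each cookie there leaves $A$ with probability bounded below. So the two classical procedures below terminate. Fix a finite set $\Lambda$.

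**Abelian property [DF].** Place finitely many tokens in $\Lambda$. Move them one step at a time, always using the first unused arrow, until all have left $\Lambda$. The number of arrows used at each vertex does not depend on the order of the moves. It is nondecreasing in the initial configuration.

**Cycle popping [W].** As long as the top arrows in $\Lambda$ contain a directed cycle, delete that cycle. The number $U(v)=U_\Lambda(v)$ of arrows deleted at $v$ does not depend on the order. The final top arrows form a forest directed out of $\Lambda$.

One may start the popping by following the walk from $x$ and deleting its loops as they form. Its loop erasure is then the forest path from $x$. Hence the walk and this path leave $\Lambda$ by the same arrow. Also, the number $L^x(v)$ of visits to $v$ before the walk leaves $\Lambda$ satisfies
$$L^x(v)\le U_\Lambda(v)+1,\quad\text{with equality if }x=v.\tag{2.1}$$
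Thus, as $\Lambda\uparrow\mathbb Z^d$, $U_\Lambda(v)$ increases to the total number $U_\infty(v)$ of returns to $v$ by the walk started at $v$.

**Lemma 4** (compare [Ch]). *In an irreducible stationary ergodic environment, either $U_\infty\equiv\infty$ a.s. and the walk is recurrent, or $U_\infty$ is a.s. finite everywhere and the walk is transient.*

*Proof.* If $U_\infty(v)=\infty$, the walk from $v$ visits every vertex infinitely often, by irreducibility. Then (2.1) gives $U_\infty\equiv\infty$. This event is shift-invariant, so it has probability zero or one. On its complement, (2.1) gives transience. ∎

For $u:\Lambda\to\{0,1,\dots\}$ define two events.

- $\mathcal C_u$: each $v\in\Lambda$ is the head of exactly $u(v)$ of the arrows $\xi_w(j)$ with $w\in\Lambda$ and $j\le u(w)$.
- $\mathcal A_u$: the arrows $\xi_v(u(v)+1)$, $v\in\Lambda$, contain no cycle.

**Lemma 5.** $\{U=u\}=\mathcal C_u\cap\mathcal A_u$.

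*Proof.* Clearly $U$ has both properties. It suffices to show that $\mathcal C_u\cap\mathcal C_{u'}\cap\mathcal A_{u'}$ forces $u\le u'$.

Let $D=\{u>u'\}$. The set $D$ receives $\sum_D(u-u')$ more arrows under $u$ than under $u'$. This is exactly the number of arrows counted by $u$ but not by $u'$, so all of those point into $D$. They include $\xi_v(u'(v)+1)$ for every $v\in D$. This gives a cycle unless $D$ is empty. ∎

Let $P_u$ be the *frozen* Markov kernel that always uses the cookie $\omega_v(u(v)+1,\cdot)$ at $v$, killed on leaving $\Lambda$. Let $G_u=(I-P_u)^{-1}$. The inverse exists in the setting of Theorem 1, also when cookies are allowed to send the walk to a cemetery.

**Proposition 6.** *Fix $\omega$ such that all $G_u$ exist. For $x,v\in\Lambda$ and $k\ge0$,*
$$P_\omega\big(L^x(v)>k\big)=E_\omega\big[G_U(x,v);\,U(v)=k\big].\tag{2.2}$$

*Proof.* Let $\mathcal A_u^{x,v}$ be the event that the arrows $\xi_w(u(w)+1)$, $w\ne v$, contain no cycle and lead from $x$ to $v$. The matrix-tree theorem and its version for cofactors [Cha] state that
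$$P_\omega(\mathcal A_u)=\det(I-P_u),\qquad P_\omega(\mathcal A_u^{x,v})=\det(I-P_u)\,G_u(x,v).$$

Redirect the arrow $\xi_v(k+1)$ to a new point $\dagger\notin\Lambda$. Then $L^x(v)>k$ exactly when the modified walk from $x$ exits at $\dagger$. Equivalently, the modified forest path from $x$ exits at $\dagger$. By Lemma 5 for the modified stacks, this event is the disjoint union of $\mathcal C_u\cap\mathcal A_u^{x,v}$ over $u$ with $u(v)=k$.

The event $\mathcal C_u$ is independent of the arrows $\xi_w(u(w)+1)$. Therefore
$$P_\omega(\mathcal C_u\cap\mathcal A_u^{x,v})=P_\omega(\mathcal C_u)P_\omega(\mathcal A_u)\,G_u(x,v)=P_\omega(U=u)\,G_u(x,v).$$
Sum over $u$. ∎

The frozen kernel $P_U$ does not depend on the starting point. So (2.2) lets us apply estimates for Markov chains to the ERW.

## 3. Proof of Theorem 1

### 3.1 Two estimates for Markov chains

In this subsection we consider a Markov kernel with balanced steps of length at most $R$, none of them identically zero. Write $G_A$ for its Green function killed outside $A$, and $\mathbb B(v,r)$ for the open ball. The first lemma is a discrete Alexandrov–Bakelman–Pucci estimate, as in [La, KT].

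**Lemma 7.** *Let $A$ have diameter at most $r$, where $r\ge1$. If $f\ge0$ is supported on $\kappa$-elliptic sites, then*
$$\sum_vG_A(x,v)f(v)\le Cr\|f\|_{\ell^d(A)}.$$

*Proof.* Let $\phi=G_Af$ and $m=\max\phi$. For each slope $a\in\mathbb R^d$ with $|a|<m/(r+2R)$, the function $\phi(x)-a\cdot x$ attains its maximum over the $R$-neighbourhood of $A$ at some $v\in A$. For a step $z$ from $v$, the variable $\phi(v)+a\cdot z-\phi(v+z)$ is nonnegative and has mean $f(v)$.

So two slopes $a,a'$ belonging to the same $v$ satisfy $E|(a-a')\cdot z|\le2f(v)$. If $f(v)=0$, these slopes lie in a hyperplane. Otherwise they form a set of diameter at most $2Rf(v)/\kappa$. Comparing volumes gives $(m/(r+2R))^d\le C\sum_A f^d$. ∎

**Lemma 8.** *If $d\ge3$ and all sites are $\kappa$-elliptic, then $\sum_{v\in\Lambda}G_\Lambda(v,v)\le C|\Lambda|$ for every cube $\Lambda$.*

*Proof.* We first prove a mean value inequality. If $\phi\ge0$ is harmonic in $\mathbb B(v,r)$, then
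$$\phi(v)\le Cr^{-d}\sum_{\mathbb B(v,r)}\phi.\tag{3.1}$$
We may assume $\phi(v)>0$. Let $x\in\mathbb B(v,r)$ maximize $\phi(x)(r-|x-v|)^d$, and put $t=r-|x-v|$. It suffices to show that
$$A=\{y\in\mathbb B(x,t/4):\phi(y)\ge\phi(x)/2\}$$
has at least $ct^d$ points. This is clear if $t\le4R$.

Otherwise, note that $\phi\le2^d\phi(x)$ on $\mathbb B(x,t/2)$. Stop the chain from $x$ at its exit time $\tau$ from $A$. By optional stopping, $|X_\tau-x|\ge t/4$ with probability at least $2^{-d-1}$. By Lemma 7,
$$ct^2\le E|X_\tau-x|^2\le R^2E\tau\le Ct|A|^{1/d}.$$
This proves (3.1).

Apply (3.1) to $\phi=G_{\mathbb B(v,2r)}(\cdot,v)-G_{\mathbb B(v,r)}(\cdot,v)$. We get
$$G_{\mathbb B(v,2r)}(v,v)-G_{\mathbb B(v,r)}(v,v)\le Cr^{-d}\sum_{x\in\mathbb B(v,r)}G_{\mathbb B(x,3r)}(x,v).$$
Sum over $v\in\Lambda$, for $r\le\operatorname{diam}\Lambda$. At most $C|\Lambda|$ points $x$ occur, and $\sum_vG_{\mathbb B(x,3r)}(x,v)\le Cr^2$. So the sum is at most $Cr^{2-d}|\Lambda|$. Finally, sum over dyadic $r$. ∎

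### 3.2 Transience

Sum (2.2) over $k$ with $x=v$, and apply Lemma 8 to $P_U$, extended outside $\Lambda$ by any $\kappa$-elliptic balanced cookies. This gives
$$\sum_{v\in\Lambda}E[U_\Lambda(v)+1]=E\sum_{v\in\Lambda}G_U(v,v)\le C|\Lambda|.$$
By stationarity and monotone convergence, $E[U_\infty(0)+1]\le C$. With (2.1), this proves (b).

### 3.3 Recurrence

**Lemma 9.** *Let $d=2$. Uniformly over balanced environments satisfying (E1), and over balanced nearest-neighbour environments, $E_\omega|\{X_1,\dots,X_n\}|=o(n)$.*

*Proof.* We first show that for each $\eta>0$ and all large $n$, the walk stays in $[-s,s]^2$, where $s=\eta\sqrt n$, for $n$ steps with probability at least $c(\eta)>0$.

In the nearest-neighbour case, construct the walk by first choosing an axis and then reading the next sign from a sequence of fair signs reserved for that axis. It suffices that two independent simple random walks stay in $[-s,s]$ for $n$ steps.

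Under (E1), put $g(x)=e^{-\beta|x|^2/s^2}-e^{-\beta}$. For $|x|<s$, Taylor's formula gives
$$Eg(x+z)-g(x)\ge s^{-2}e^{-\beta|x|^2/s^2}\big(2\beta^2\kappa|x|^2/s^2-\beta R^2-o(1)\big).$$
For large fixed $\beta$, this is nonnegative when $|x|\ge s/2$, and at least $-Cs^{-2}g(x)$ otherwise. Since $g\le0$ outside the ball, the probability of staying inside is at least $(1-C/s^2)^ng(0)$.

Now let $a_n$ be the supremum of the expected range over either class. Each class is closed under removing eaten cookies. So $a_n$ is subadditive and $a_n/n\to a$. Cut time into blocks of a large fixed length and apply Azuma's inequality to the ranges of the blocks. This shows that the range exceeds $(a+\varepsilon)n$ with probability $o(1)$, uniformly over the class.

If $a>0$, the first part shows that the range is at most $an/2$ with probability at least some $c>0$. Hence $a\le(1-c)(a+\varepsilon)+ca/2$ for every $\varepsilon>0$, which is impossible. ∎

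Take $\Lambda=\mathbb B(0,r)$ and $n=\lfloor r^2/(2R^2)\rfloor$. By Doob's inequality, the walk stays in $\Lambda$ for $n$ steps with probability at least $1/2$. By Lemma 9, for every fixed $K$ and all large $r$,
$$E\sum_v(L^0(v)-K)_+\ge n/2-o(n)\ge cr^2,$$
where $c$ does not depend on $K$.

For large $K$, the frozen cookie is $\kappa$-elliptic wherever $U(v)\ge K$. By (2.2), Lemma 7 and Jensen's inequality, the left side equals
$$E\sum_vG_U(0,v)\mathbf 1_{\{U(v)\ge K\}}\le Cr\,E\,|\{v:U(v)\ge K\}|^{1/2}\le Cr^2P(U_\infty(0)\ge K)^{1/2}.$$
Thus $P(U_\infty(0)=\infty)>0$, and Lemma 4 proves (a).

### 3.4 The invariance principle

Let $f_v(j)=f(\omega_v,j)$, with $f$ bounded, measurable and nonnegative. Let $A_m$ be the sum of $f_v(j)$ over the cookies $(v,j)$ eaten in the first $m$ steps. We prove a law of large numbers for $A_m$.

By (b), $U_\infty$ is finite. Let $\Pi$ be the transition operator of the configuration $(\omega,\xi)$ seen from the frozen chain $P_{U_\infty}$. This operator has at most one invariant probability $Q\ll P$. Indeed, the positive part of the difference of two invariant densities is invariant. By ellipticity its support is shift-invariant, and so it is null or full.

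Independently redirect each arrow $(v,j)$ to a cemetery $\dagger_1$ with probability $1/n$, and to a cemetery $\dagger_2$ with probability $f_v(j)/n$. Let $U_n$ and $G_n$ be the resulting popping counts and frozen Green function in $\mathbb B(0,n)$. For a random field $\phi$, put
$$\langle\phi\rangle_n=\frac1nE\sum_vG_n(0,v)\phi(v).$$
By (2.2), the probabilities that the ERW ends in the two cemeteries are
$$P(\dagger_1)=\langle1\rangle_n,\qquad P(\dagger_2)=\langle f_v(U_n(v)+1)\rangle_n.\tag{3.2}$$
Their sum tends to one, by Doob's inequality.

Cut the frozen trajectory into passages, each ending when it has moved distance $\sqrt n$. A passage is killed with probability at least $c$, and the $i$-th passage lies in $\mathbb B(0,2i\sqrt n)$. So Lemma 7 and Jensen's inequality give
$$\langle|\phi|\rangle_n\le C\sum_{i\ge1}ie^{-ci}\sup_{|v|\le2i\sqrt n}\|\phi(v)\|_{L^d(P)}.\tag{3.3}$$
Also, $P(U_n(v)\ne U_\infty(v))\to0$ uniformly in $|v|\le n/2$. This follows from (2.1), since the walk from $v$ makes its last return in finite time.

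For a bounded function $\Psi$ of $(\omega,\xi)$, let $\Psi_v$ be its shift by $v$, and put $\nu_n(\Psi)=\langle\Psi_v\rangle_n$. By (3.3), the densities of the measures $\nu_n$ are bounded in $L^{d/(d-1)}(P)$, so they have weak limit points.

Applying $G_n$ to $(I-P_{U_n})\Psi_\cdot$ gives a bounded function. Moreover, $(I-P_{U_n})\Psi_\cdot(v)=(\Psi-\Pi\Psi)_v+O(1/n)$ unless $U_n(v)\ne U_\infty(v)$ or $|v|>n/2$. Hence (3.3) gives $\nu_n(\Psi-\Pi\Psi)\to0$.

Every limit point is therefore invariant, and it is nonzero by (3.2). So $Q$ exists and every limit point is a multiple of $Q$. With $\bar f=E_Qf_0(U_\infty(0)+1)$, (3.2) now gives $P(\dagger_1)\to1/(1+\bar f)$. In terms of the unkilled walk,
$$E\int_0^\infty\exp\big(-t-A_{\lfloor nt\rfloor}/n\big)\,dt\longrightarrow\frac1{1+\bar f}.$$

Apply this to $af+b$ for all $a,b\ge0$. If $T$ is an independent standard exponential variable, we find that $(T,A_{\lfloor nT\rfloor}/n)$ converges in law to $(T,\bar fT)$. Thus $A_{\lfloor nT\rfloor}/n-\bar fT\to0$ in probability. Since $A$ has bounded increments, $A_n/n\to\bar f$ in probability.

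Taking $f_v(j)=2\omega_v(j,e_i)$ gives convergence of the predictable covariance, which is diagonal with entries at least $\kappa$. The martingale functional central limit theorem gives the invariance principle.

Taking $f=\mathbf 1_{\{j=k+1\}}$ shows that the proportion of steps that are $(k+1)$-th departures tends to $Q(U_\infty(0)=k)$. These limits are nonincreasing in $k$ and sum to one, so the first is positive. This proves (c). ∎

## 4. Proof of Theorem 2

We may assume that the first coordinate $\delta_1$ of $\delta$ is positive. Let $\Lambda$ be a cube whose side $n$ is a multiple of $L\ge3$. Let $s_v(j)$ be the first coordinate of $\xi_v(j)-v$. Put
$$Y=\sum_{v\in\Lambda}s_v(U(v)+1),\qquad D=\{v\in\Lambda:U(v)<M\}.$$
Thus $Y$ is the total drift of the final forest. We bound its mean from both sides.

**Lower bound.** Popped cycles have zero displacement, so $Y=\sum_v\sum_{j\le U(v)+1}s_v(j)$. By (2.1), $U(v)$ is integrable and the event $\{U(v)+1\ge j\}$ does not depend on $\xi_v(j)$. The terms with $j>M$ therefore have mean zero, and
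$$EY\ge\delta_1|\Lambda|-M\,E|D|.\tag{4.1}$$

**Upper bound.** Condition on $U$ and on the first $M$ arrows of all stacks. By Lemma 5, the forest is uniform among the forests having the prescribed arrows on $D$. Call these forests compatible. Give each forest weight $(2d)^{-|\Lambda|}$. Let $z$ be the total weight of the compatible forests, and let $Z(s)$ be the weighted sum of $e^{sY}$ over all forests.

Partition $\Lambda$ into cubes of side $L$. Let $D'$ consist of the cubes meeting $D$, together with the inner boundaries of all other cubes. Then $|D'|\le L^d|D|+2d|\Lambda|/L$.

From every vertex of $D'$ there is a path to $\Lambda^c$ within $D'$ that obeys the prescribed arrows. To find one, follow a compatible forest, and replace each passage through a cube disjoint from $D$ by a path in the inner boundary of that cube. This boundary is connected because $d\ge2$.

First steps of shortest such paths define a forest on $D'$. Any acyclic choice of arrows on $\Lambda\setminus D'$ completes it to a compatible forest. Uniform arrows on $\Lambda\setminus D'$ are acyclic with probability at least $Z(0)$. Hence
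$$z\ge(2d)^{-|D'|}Z(0).$$

Let $P_0$ be the simple random walk kernel killed outside $\Lambda$, and let $m=(\cosh s-1)/d$. The matrix-tree theorem and conjugation by $e^{sx_1}$ give $Z(s)=\det((1+m)I-P_0)$. The eigenvalues of $I-P_0$, indexed by $k\in\{1,\dots,n\}^d$, are at least $c|k|^2/n^2$. So for $0<s\le1$,
$$\log\frac{Z(s)}{Z(0)}\le|\Lambda|\int_{[0,1]^d}\log\Big(1+\frac{Cs^2}{|x|^2}\Big)dx\le Cs^{3/2}|\Lambda|.$$
Here we used $\log(1+y)\le Cy^{3/4}$ and $d\ge2$. Conditional Jensen's inequality now gives
$$sEY\le E\log\frac{Z(s)}z\le Cs^{3/2}|\Lambda|+C\,E|D'|.$$

Let $\eta=P(U_\infty(0)<M)$, which is the limit of $E|D|/|\Lambda|$. Combining the last bound with (4.1) gives
$$\delta_1\le M\eta+Cs^{1/2}+\frac Cs\Big(L^d\eta+\frac1L\Big).$$
If $\eta=0$, letting $L\to\infty$ and then $s\to0$ contradicts $\delta_1>0$. So $\eta>0$, and Lemma 4 gives transience. ∎

## 5. Strips: a Ray–Knight process

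In Sections 5 and 6 the walk comes from the right and is stopped at the *target* $C_0$. The drift towards the target is $\theta=-\delta$, of either sign. By reflection, the results also apply to a target on the right, with $\theta=\delta$.

Let $\mathcal F_y$ be generated by the stacks in columns $1,\dots,y$. The local time in column $y$ is not $\mathcal F_y$-measurable. We construct an adapted process that approximates it and has the drift and variance of a squared Bessel process.

### 5.1 Runs, roughness and flatness

For $N\le\infty$, let $\xi^N$ be the stacks with their first $M$ arrows deleted in all columns $x>N$. A *$y$-run* is a walk that is driven by some $\xi^N$ with $N\ge y$, starts in a column $x>y$, and reaches $C_0$, where it is stopped. We write $u(v)$ for its number of departures from $v$, and $m_x=\max_{C_x}u/\pi$.

A walk that visits one vertex infinitely often visits them all. If $N<\infty$, the walk cannot escape to $+\infty$, because $h$ is a martingale beyond column $N$. So for finite $N$ it a.s. reaches $C_0$.

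The time spent in columns $1,\dots,y$ has all moments, uniformly in $N$. Indeed, there is always a $p$-positive path to $C_0$ within these columns, and cookies can spoil only boundedly many attempts to follow one.

Define the *roughness* $r_x$ as the least $r\ge1$ such that
$$\big|\#\{i<k\le j:\xi_v(k)=w\}-(j-i)p(v,w)\big|\le(rj)^{1/40}(j-i)^{1/2}$$
for all $v\in C_x$, all $w$, and $0\le i<j$. The $r_x$ are i.i.d. By Hoeffding's inequality and a union bound, they have all moments.

For a function $g$, put
$$\mathcal E_v^g(j)=\sum_{k\le j}\big(g(\xi_v(k))-g(v)\big)-j(p-I)g(v).$$
Let $\operatorname{osc}_xg$ be the oscillation of $g$ on columns $x-1,x,x+1$. Then, for $v\in C_x$ and $i\le j$,
$$|\mathcal E_v^g(j)-\mathcal E_v^g(i)|\le C\operatorname{osc}_xg\,(r_xj)^{1/40}(j-i)^{1/2}.\tag{5.1}$$
The same bound holds for the stacks $\xi^N$.

For distinct $v,v'\in C_x\cup C_{x+1}$, there is a bounded function $g$ with
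$$(p-I)g=\frac{\mathbf 1_v}{\pi(v)}-\frac{\mathbf 1_{v'}}{\pi(v')},\qquad\operatorname{osc}_zg\le Ce^{-\lambda|z-x|},$$
where $\lambda>0$ is a constant. Take a multiple of the probability that the $p$-chain hits $v'$ before $v$. The equation holds because this chain is recurrent with invariant measure $\pi$. The oscillation contracts from one column to the next, because the hitting distributions of a column from the vertices of an adjacent column have a common atom.

Summing the increments of $g$ along a run gives
$$\frac{u(v)}{\pi(v)}-\frac{u(v')}{\pi(v')}=O(1)-\sum_w\mathcal E_w^g(u(w)).\tag{5.2}$$

Set $q=e^{-\lambda/100}$ and
$$\rho_y=\max_{1\le x\le y}q^{y-x}r_x,\qquad\rho_y^+=\sup_{x>y}q^{x-y}r_x,\qquad\rho_y^*=\rho_y\vee\rho_y^+.$$
These variables have all moments, uniformly in $y$, and $\rho_y^+$ is independent of $\mathcal F_y$.

**Lemma 10.** *For a run, let $H=m_y+\rho_y^*$. For $x\ge1$ and $v\in C_x\cup C_{x+1}$,*
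$$m_x+r_x\le Cq^{-|x-y|}H,\qquad|u(v)/\pi(v)-m_x|\le Cq^{-|x-y|}H^{0.55}.$$

*Proof.* Let $A=\sup_xq^{|x-y|}(m_x+r_x)$, which is finite. By (5.1) and (5.2), the second bound holds with $A$ in place of $H$. Summing the resulting bounds on $|m_{x+1}-m_x|$ gives $A\le H+CA^{0.55}$. Hence $A\le CH$. ∎

For a $y$-run, define
$$Z_y=y+\sum_{x=1}^y\sum_{v\in C_x}\sum_{k\le u(v)}\big(h(\xi_v(k))-h(v)\big).$$
Telescope over the sojourns in columns $1,\dots,y$. There is one more jump from $C_{y+1}$ to $C_y$ than in the other direction. So, with $w$ denoting the landing vertex of a jump,
$$Z_y=h(\text{final vertex})+\sum_{\text{jumps }C_y\to C_{y+1}}(h(w)-y)-\sum_{\text{jumps }C_{y+1}\to C_y}(h(w)-y).\tag{5.3}$$

By Lemma 10, each such jump $v\to w$ occurs $\pi(v)p(v,w)m_y+O(H^{0.55})$ times. Thus $Z_y=J(h)m_y+O(H^{0.55})$, where
$$J(g)=\sum_{v\in C_0,\,w\in C_1}\pi(v)p(v,w)g(w)-\sum_{v\in C_1,\,w\in C_0}\pi(v)p(v,w)g(w).$$
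Zero drift means $J(1)=0$. Invariance of $\pi$ gives
$$\sigma^2=\sum_{v\in C_1}\pi(v)(p-I)h^2(v)=J((h+1)^2)-J(h^2)=2J(h).$$
Therefore
$$Z_y=\tfrac12\sigma^2m_y+O(H^{0.55}).\tag{5.4}$$

### 5.2 Locality

Given nonnegative integers $n(v)$, $v\in C_y$, place a token at the head of each of the first $n(v)$ arrows at $v$. Move the tokens lying in columns $1,\dots,y-1$ until they leave these columns. Let $\Phi_y(n)$ be the number of tokens in $C_0$. The function $\Phi_y$ is $\mathcal F_y$-measurable, and it is nondecreasing by the abelian property.

For a $y$-run, $\Phi_y(u|_{C_y})=1$. If we omit the last departure from $C_y$, the value is $0$.

**Lemma 11.** *Let $u,u'$ come from $y$-runs in two stack configurations that agree in columns $1,\dots,y$. Put $H=m_y+m_y'+\rho_y^*+\rho_y^{*\prime}$. Then*
$$|m_y-m_y'|\le CH^{0.55},\qquad|Z_y-Z_y'|\le CH^{0.35}.$$

*Proof.* Let $1\le x\le y$. We cannot have $u>u'$ on all of $C_x$. If we did, omitting the last departure of $u$ from $C_x$ would contradict the monotonicity of $\Phi_x$. Likewise we cannot have $u'>u$ on all of $C_x$.

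Hence $d_x=\max_{C_x}|u-u'|/\pi$ is at most the oscillation of $(u-u')/\pi$ on $C_x$. Lemma 10 gives $d_x\le Cq^{x-y}H^{0.55}$, which proves the first claim. By (5.1), for $v\in C_x$ with $x\le y$,
$$|\mathcal E_v^g(u(v))-\mathcal E_v^g(u'(v))|\le C\operatorname{osc}_xg\;q^{x-y}H^{0.325}.\tag{5.5}$$

Let $K=\lceil\lambda^{-1}\log H\rceil+1$, so that $q^{-K}\le CH^{0.01}$. Taking $g=h$ in (5.5), each column in $(y-K,y]$ contributes at most $CH^{0.335}$ to $|Z_y-Z_y'|$. This finishes the proof if $y\le K$.

Otherwise, let $x\in\{y-K,y-K+1\}$, and subtract the identities (5.2) for the two runs. By (5.5), the columns up to $y$ contribute at most $CH^{0.335}$. By Lemma 10, the columns beyond $y$ contribute at most $Ce^{-\lambda K}H^{0.55}\le C$. Thus $d_x\le CH^{0.335}$, and (5.3) gives $|Z_{y-K}-Z'_{y-K}|\le CH^{0.335}$. Adding the last $K$ columns proves the claim. ∎

The exponent $0.35$ is below $1/2$. So the dependence of $Z_y$ on later columns is smaller than a single typical increment.

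### 5.3 The adapted process

**Proposition 12.** *There is an adapted process $(W_y)_{y\ge1}$, with all moments finite, such that the following hold with*
$$S_y=W_y\vee\rho_y,\qquad H_y=S_y+\rho_y^*,\qquad\Delta_y=W_{y+1}-W_y.$$

*(i) For every $y$-run, $|Z_y-W_y|\le C(m_y+\rho_y^*)^{0.35}$, $m_y\le CH_y$, and*
$$u(v)=2\sigma^{-2}\pi(v)W_y+O(H_y^{0.55})\qquad(v\in C_y\cup C_{y+1}).\tag{5.6}$$

*(ii) $|\Delta_y|\le CH_y^{0.55}$ and $E[\Delta_y^2\mid\mathcal F_y]=2W_y+O(S_y^{0.9})$.*

*(iii) On $\{W_y\ge S_y/2\}$, $E[\Delta_y\mid\mathcal F_y]=1-\theta+O(1/S_y)$.*

*Proof.* For finite $N\ge y$, let $Z_y^N$ come from the run driven by $\xi^N$ from a fixed vertex of $C_{N+1}$. Put $W_y^N=E[Z_y^N\mid\mathcal F_y]$. Choose a subsequence of $N$ along which every $W_y^N$ converges weakly in $L^2$. Call the limit $W_y$.

Compare a given $y$-run with the $N$-th run in a configuration whose columns beyond $y$ have been resampled. The first claim of Lemma 11 lets us drop $m_y'$ from $H$, at the cost of a constant factor. Averaging the second claim over the resampling gives
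$$|Z_y-W_y^N|\le C(m_y+\rho_y^*)^{0.35}.$$
This is a closed convex condition on $W_y^N$, so it passes to the weak limit. The rest of (i) follows from (5.4) and Lemma 10.

Note that $E[H_y^k\mid\mathcal F_y]\le C_kS_y^k$. Fix $N\ge y+1$. By (i) and Lemma 10,
$$\Delta_y=Z^N_{y+1}-Z^N_y+O(H_y^{0.35}),\qquad Z^N_{y+1}-Z^N_y=1+D+V.$$
Here $D$ and $V$ are the sums of the $h$-increments of the arrows used in $C_{y+1}$ with index at most $M$ and greater than $M$, respectively. The term $D$ is bounded, and $|V|\le CH_y^{0.55}$ by (5.1).

Given $\mathcal F_y$, $V$ is the terminal value of a square-integrable martingale indexed by the time of the walk. So it has mean zero, and by (5.6),
$$E[V^2\mid\mathcal F_y]=E\Big[\sum_{v\in C_{y+1}}\sigma_v^2(u(v)-M)_+\,\Big|\,\mathcal F_y\Big]=2W_y+O(S_y^{0.55}).$$
This proves (ii).

The total increment of the first $M$ arrows of all stacks in $C_{y+1}$ is independent of $\mathcal F_y$ and has mean $-\theta$. It equals $D$ unless $u(v)<M$ for some $v\in C_{y+1}$. By (5.6), that forces $W_y\le CH_y^{0.55}$. Hence
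$$\big|E[W^N_{y+1}-W_y^N\mid\mathcal F_y]-(1-\theta)\big|\le C\,P(W_y\le CH_y^{0.55}\mid\mathcal F_y).$$
This also passes to the weak limit, and it gives (iii). ∎

Taking conditional expectations in (5.6) shows also that $|W_y|\le CS_y$. Call $y$ *calm* if $W_y\ge\rho_y$, so that $S_y=W_y$.

**Lemma 13.** *For each $\alpha>0$,*
$$E[S_{y+1}^\alpha-S_y^\alpha\mid\mathcal F_y]\le\alpha(\alpha-\theta)S_y^{\alpha-1}+O(S_y^{\alpha-1.1}),$$
*with equality if $y$ is calm. If $y$ is calm, then $y+1$ is calm and $|S_{y+1}-S_y|\le CS_y^{0.55}$, except with conditional probability $O(S_y^{-k})$ for every $k$.*

*Proof.* Always $S_{y+1}\le CH_y$, so we may assume that $S=S_y$ is large. The event $\{\rho_y^+>q^2S\}$ contributes $O(S^{-k})$ to all the conditional probabilities and moments involved. Off this event, $|\Delta_y|\le CS^{0.55}$ and $\rho_{y+1}\le qS$. This proves the last assertion.

If $W_y<S-S^{0.6}$, then off this event $S_{y+1}\le S-S^{0.6}/2$, which is more than enough. Otherwise $S_{y+1}\le S+\Delta_y$ there, with equality if $y$ is calm. Expand $(S+\Delta_y)^\alpha$ to second order and use Proposition 12. The remainder is $O(S^{\alpha-1.35})$. ∎

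## 6. Strips: regeneration

### 6.1 Cuts

Fix a $p$-positive jump from $(1,o)$ to $(0,o')$. Fix also a spanning tree of $p$-positive jumps in a column, directed towards $o$. Column $y$ is a *funnel of depth $K$* if the first $K$ arrows at $(y,o)$ point to $(y-1,o')$, and the first $K$ arrows at each other vertex follow the tree.

Release tokens at $(y,o')$ one at a time, moving each until it leaves columns $1,\dots,y$. Let $K_y$ be the number released until one reaches $C_0$, and put $K_0=1$. Call $y\ge1$ a *cut* if column $y$ is a funnel of depth $K_{y-1}$. This event belongs to $\mathcal F_y$.

A walk first entering a cut $y$ from the right is led to $(y,o)$. It then reaches $C_0$ without returning to $C_{y+1}$, along a path that does not depend on its entry point. This has three consequences.

- The cuts beyond a cut $y$ are exactly the cuts for the target $C_y$. So the successive cuts $0=\zeta_0<\zeta_1<\cdots$ form a possibly terminating renewal process, with i.i.d. blocks of stacks.
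- Let $t_i$ be the time taken from $(\zeta_i,o)$ to $C_{\zeta_{i-1}}$, plus the tree distance from the landing point to $o$. It is a function of the $i$-th block. We write $(\zeta,t)=(\zeta_1,t_1)$.
- At a cut, $|Z_y^N|\le C$ by (5.3), so $|W_y|\le C$. Thus a calm column with large $S_y$ is not a cut.

**Lemma 14.** *Fix an integer $A\ge1$.*

*(i) There is $c(A)>0$ such that $P(y+1\text{ is a cut}\mid\mathcal F_y)\ge c(A)$ on the event $\{r_y\le A,\ \Phi_y(A,\dots,A)\ge1\}$, and also on the event $\{S_y\le A\}$.*

*(ii) For some $y$, with positive probability $y<\zeta$, $y$ is calm, and $S_y\ge A$.*

*Proof.* (i) Suppose that $k$ tokens have been released at $(y,o')$ and none has reached $C_0$. The departure counts satisfy $u(y,o')\ge k$. For $v,w\in C_y$ they also satisfy
$$u(w)\ge p(v,w)u(v)-(r_yu(v))^{1/40}u(v)^{1/2}.$$
The column is strongly connected. So if $r_y\le A$ and $k\ge k(A)$, then $u\ge A$ on $C_y$. On the first event this is impossible, and hence $K_y\le k(A)$. Column $y+1$ is a funnel of depth $k(A)$ with positive probability, independently of $\mathcal F_y$.

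On $\{S_y\le A\}$ we have $r_y\le A$, and a $y$-run has $m_y\le C(A+\rho_y^+)$. Since $\rho_y^+$ is independent of $\mathcal F_y$, it follows that $\Phi_y(A',\dots,A')\ge1$ a.s. on this event, for a constant $A'\ge A$. So the first case applies.

(ii) For each vertex type, choose a deterministic sequence of $p$-positive arrows with two properties. The count of each $w$ among the first $j$ terms is $jp(v,w)+O(1)$, and all partial sums of $h$-increments are nonnegative. For example, list each $w$ at the times $k/p(v,w)$, $k\ge1$, and prefix finitely many copies of an arrow with maximal increment.

Consider the event that all stacks in columns $1,\dots,y$ begin with the first $K$ terms of these sequences, and that $\rho_y^*\le r_0$. For a suitable constant $r_0$, it has positive probability for all $y$ and all $K\ge M$.

On this event none of these columns is a funnel. Indeed, their first arrows do not decrease $h$, whereas a funnel leads from $(x,o')$ to $(x-1,o')$. So $y<\zeta$.

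Take a $y$-run. If $u\le K$ on columns $1,\dots,y$, then $Z_y\ge y$. Otherwise $m_y+r_0\ge cq^yK$ by Lemma 10. Choose $y$ large and then $K$ large. In both cases, (5.4) and Proposition 12(i) give $W_y\ge A\vee r_0$. ∎

### 6.2 Sharp tails

The next result extends the main estimate of [KM] to strips. As there, we combine a hitting estimate with a diffusion approximation.

**Proposition 15.** *If $\theta<1$, then $E\zeta=\infty$. If $\theta\ge1$, there is $c_*\in(0,\infty)$ such that*
$$P(\zeta>n)\sim\frac{c_*\,n^{-\theta}}{\Gamma(1+\theta)},\qquad P(t>n)\sim\frac{c_*\,(2\sigma^2n)^{-\theta/2}}{\Gamma(1+\theta/2)}.$$

*Proof.* **Step 1: a lower bound.** If $\theta<1$, let $\psi(s)=s^\alpha$ with $\max(\theta,0)<\alpha<1$. If $\theta\ge1$, let $\psi(s)=s^\theta-s^{\theta-0.05}$.

By Lemma 13, for large $A$ the process $\psi(S_y)\mathbf 1_{\{y\text{ calm}\}}$ is a submartingale until $S_y\le A$ or $y$ is not calm. No cut occurs before that time, and the value at that time is at most $\max_{[1,A]}\psi$. By Lemma 14(ii), with positive probability we can start it at some fixed $y_0<\zeta$ from a value larger than this maximum plus one. Optional stopping gives
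$$E[\psi(S_n);\,n<\zeta]\ge c\qquad(n\ge y_0).\tag{6.1}$$

Suppose $\theta<1$ and $E\zeta<\infty$. Lemma 13 with exponent $1$ gives $\sup_nES_{n\wedge\zeta}<\infty$. By Hölder's inequality, the left side of (6.1) is then at most $CP(\zeta>n)^{1-\alpha}$, which tends to zero. This contradiction proves the first claim. From now on, $\theta\ge1$.

**Step 2: time bounds.** By Lemma 14(i), the conditional expected number of future times $y<\zeta$ with $S_y\le A$ is at most $1/c(A)$. By Lemma 13, the drift of $S_y^{1/2}$ is at most $-cS_y^{-1/2}+C\mathbf 1_{\{S_y\le A\}}$.

Start from any stopping time $y<\zeta$ with $S_y<n$, and let $\tau$ be the next time that $S\ge n$. Optional stopping gives
$$P(\tau\le\zeta\mid\mathcal F_y)\le C(S_y/n)^{1/2},\qquad E[\tau\wedge\zeta-y\mid\mathcal F_y]\le Cn.\tag{6.2}$$
In particular, $\zeta<\infty$ a.s. The second bound is uniform, so iterating it bounds the conditional $k$-th moment by $C_kn^k$.

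**Step 3: the probability of reaching level $n$.** Let $\tau_n=\inf\{y\ge1:S_y\ge n\}$ and $\varphi(s)=s^\theta+s^{\theta-0.05}$. By Lemma 13, the drift of $\varphi(S_y)$ has the form $C\mathbf 1_{\{S_y\le A\}}-D_y$ with $D_y\ge0$. By (6.2) we may apply optional stopping:
$$E\varphi(S_{\tau_n\wedge\zeta})=E\varphi(S_1)+C\,E\sum_{y<\tau_n\wedge\zeta}\mathbf 1_{\{S_y\le A\}}-E\sum_{y<\tau_n\wedge\zeta}D_y.$$
Both sums increase with $n$. The first has bounded mean and $\varphi\ge0$, so the left side converges. The part $E[\varphi(S_\zeta);\zeta<\tau_n]$ is increasing and bounded, so it converges too. Hence
$$E[\varphi(S_{\tau_n});\tau_n\le\zeta]\to c_*<\infty.$$
Stopping the submartingale of Step 1 at $\tau_n$ instead of $n$ shows that $c_*>0$.

If $\tau_n\ge2$ and $\rho^+_{\tau_n-1}\le q^2n$, then $\tau_n$ is calm and $S_{\tau_n}\le n+Cn^{0.55}$. For large $n$ it is then not a cut. The remaining cases contribute $o(1)$ to the last expectation, because $E(\tau_n\wedge\zeta)\le Cn$ and $S_1$ and $\rho_y^+$ have all moments. Therefore
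$$n^\theta P(\tau_n<\zeta)\to c_*,\qquad n^\theta P(\tau_n=\zeta)\to0.\tag{6.3}$$
Moreover, given $\tau_n<\zeta$, with probability tending to one $\tau_n$ is calm and $S_{\tau_n}=n+o(n)$.

Fix an integer $k>\theta$, and split time at the times $\tau_{2^j}$. By (6.2), (6.3) and Minkowski's inequality,
$$\|\tau_n\wedge\zeta\|_k\le C\sum_{2^j\le n}(2^{-j\theta}2^{jk})^{1/k}\le Cn^{1-\theta/k}.$$
Thus, for fixed $\varepsilon,\eta>0$ and large $n$,
$$P(\tau_{\varepsilon n}\wedge\zeta>\eta n)\le C\eta^{-k}\varepsilon^{k-\theta}n^{-\theta}.\tag{6.4}$$

**Step 4: diffusion approximation.** Condition on $\tau_n<\zeta$. While $S$ stays in $(\eta n,n/\eta)$, it remains calm and has increments $O(n^{0.55})$, outside events of superpolynomially small probability. The increments have conditional mean $1-\theta+o(1)$ and second moment $2S+o(n)$.

By the standard diffusion approximation [EK, Theorem 7.4.1], $S_{\tau_n+\lfloor ns\rfloor}/n$ converges, up to its exit from $(\eta,1/\eta)$, to the solution of
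$$dY_s=(1-\theta)\,ds+\sqrt{2Y_s}\,dB_s,\qquad Y_0=1.$$
Once $S\le\eta n$, (6.2) shows that with probability $1-O(\eta^{1/4})$ it stays below $\eta^{1/2}n$ until $\zeta$, and $\zeta$ occurs within $\eta^{1/4}n$ further steps. Letting $\eta\to0$, we obtain
$$\Big(\frac{\zeta-\tau_n}n,\ \frac1{n^2}\sum_{\tau_n\le y\le\zeta}W_y\Big)\Rightarrow\Big(\mathcal T,\int_0^{\mathcal T}Y_s\,ds\Big),\tag{6.5}$$
where $\mathcal T$ is the hitting time of zero by $Y$.

The process $2Y$ is a squared Bessel process of dimension $2-2\theta$. After the time change by $\int Y\,ds$, the process $Y/\sqrt2$ is a Bessel process of dimension $2-\theta$. A Bessel process of dimension $2-2a$ started at $x$ hits zero at a time distributed as $x^2/(2\gamma_a)$, where $\gamma_a$ has the Gamma$(a)$ law. So the two limits in (6.5) have the laws of $1/\gamma_\theta$ and $1/(4\gamma_{\theta/2})$. Also, $P(\gamma_a<x)\sim x^a/\Gamma(1+a)$ as $x\to0$.

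**Step 5: conclusion.** Apply (6.3) and (6.5) at level $\varepsilon n$. Outside the event in (6.4), the earlier columns contribute at most $\eta n$ to $\zeta$ and $O(\varepsilon\eta n^2)$ to $\Sigma=\sum_{y\le\zeta}W_y$. Letting $n\to\infty$, then $\varepsilon\to0$, then $\eta\to0$, gives
$$n^\theta P(\zeta>n)\to\frac{c_*}{\Gamma(1+\theta)},\qquad n^\theta P(\Sigma>n^2)\to\frac{c_*\,2^{-\theta}}{\Gamma(1+\theta/2)}.$$

By (5.6), $t=2\Sigma/\sigma^2+O\big(\sum_{y\le\zeta}H_y^{0.55}\big)$. Outside an event of probability $o(n^{-\theta})$, both $\zeta$ and $\max_{y\le\zeta}H_y$ are $O(n^{1.1})$. The error is then $o(n^2)$, and the tail of $t$ follows. ∎

**Corollary 16.** *Let $\theta\le1$.*

*(i) The unstopped walk a.s. does not tend to $-\infty$.*

*(ii) Fix $K$, and start the walk in $C_x$. On the event that it reaches $C_0$, count the columns in $(0,x)$ that contain a vertex with fewer than $K$ departures by that time. The expected count is $o(x)$.*

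*Proof.* Since $E\zeta=\infty$, the elementary renewal theorem gives
$$\sum_{y\le x}P(y\text{ is a cut})=o(x).\tag{6.6}$$

Suppose (i) fails. Then for some $A$, with positive probability the walk tends to $-\infty$, the column just left of its start has roughness at most $A$, and each vertex of that column is visited at most $A$ times. On this event $\Phi(A,\dots,A)\ge1$ at that column, for every target to its left. By translation invariance and Lemma 14(i), $P(y+1\text{ is a cut})\ge c$ for all $y\ge1$. This contradicts (6.6).

For (ii), (5.6) shows that a counted column satisfies $S_y\le C_K\rho_y^*$. This has probability at most $P(\rho_y^*>A)+P(S_y\le C_KA)$. The second term has vanishing Cesàro averages, by Lemma 14(i) and (6.6). Let $A\to\infty$. ∎

## 7. Proof of Theorem 3

Now $\delta\ge0$ and $X_0=0$. Targets on the right have $\theta=\delta$, and targets on the left have $\theta=-\delta$.

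By Corollary 16, the walk a.s. does not tend to $-\infty$. If $\delta\le1$, it does not tend to $+\infty$ either. A walk that tends to neither end visits some vertex, and hence every vertex, infinitely often. This proves recurrence for $\delta\le1$. In all cases, the walk reaches every positive column.

### 7.1 A martingale decomposition for $\delta\le1$

Let $\mathcal M_n$ be the sum of the $h$-increments, among the first $n$ steps, made by arrows of index greater than $M$. This is a martingale. Put $R_n=\max_{k\le n}X_k-\min_{k\le n}X_k$, and define $e_n$ by
$$X_n=\mathcal M_n+\delta R_n+e_n.\tag{7.1}$$
We claim that
$$\max_{n\le T_N\wedge T_{-N}}|e_n|=o_P(N).\tag{7.2}$$

The total increments of the first $M$ arrows in the different columns are bounded and i.i.d., with mean $\delta$. So their sum over any interval in $[-N,N]$ is $\delta$ times its length, up to a uniform error $o_P(N)$. Now apply Corollary 16(ii) with $K=M$ to the finitely many targets $\pm\lfloor j\eta N\rfloor$, $1\le j\le1/\eta$. At all times before $T_N\wedge T_{-N}$, at most $2\eta N+o_P(N)$ visited columns still contain one of those arrows. Letting $\eta\to0$ proves (7.2).

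Corollary 16(ii) with arbitrary $K$ also gives $T_{\pm N}/N\to\infty$ in probability. Hence $R_n=o_P(n)$.

Solve $(I-p)g(v)=\sigma_v^2-\sigma^2$ on $F$, and sum the increments of $g$ along the walk. This shows that $\langle\mathcal M\rangle_n-\sigma^2n$ is a martingale with bounded increments plus $O(R_n+1)$. By the martingale functional central limit theorem,
$$\mathcal M_{\lfloor nt\rfloor}/\sqrt n\Rightarrow\sigma B_t.\tag{7.3}$$

### 7.2 The case $\delta<1$

Suppose $\mathcal M+e$ oscillates by at most $w$ on a time interval. Since $\delta R$ is nondecreasing, (7.1) shows that the running minimum of $X$ falls by at most $w$ there. The rise $a$ of the running maximum satisfies $a\le w+\delta(a+w)$. So $R$ grows by at most $3w/(1-\delta)$.

Apply this up to time $n\wedge T_N\wedge T_{-N}$, with $N=\lceil A\sqrt n\rceil$ and $A$ large. By (7.2) and (7.3), $R_n/\sqrt n$ is tight. Hence $e_{\lfloor nt\rfloor}/\sqrt n\to0$ locally uniformly in probability. The same oscillation bound shows that $X_{\lfloor nt\rfloor}/(\sigma\sqrt n)$ is tight, with continuous limit points.

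Any joint limit $(Y,B)$ satisfies the equation in (a). By uniform integrability, $B$ is a martingale, and so a Brownian motion, in the joint filtration. For $0\le\delta<1$ this equation has a pathwise unique solution [CD]. This proves (a).

### 7.3 The case $\delta=1$

First, for large $A$ and then large $x$, with probability close to one,
$$T_x\le Ax^2\quad\text{and}\quad T_x<T_{-Ax}.\tag{7.4}$$
Indeed, by (7.1) and (7.2), with high probability $X\ge\mathcal M-x$ until $T_x\wedge T_{-Ax}$. By (7.3), $\mathcal M$ is likely to reach $2x$ before it reaches $-(A-1)x$ and before time $Ax^2$.

Consider the cuts $N-\zeta_i$ for the target $C_N$, and let $b=N/\log N$. Proposition 15 and the classical limit theorems for i.i.d. sums give
$$\frac{\zeta_{\lfloor sb/c_*\rfloor}}N\to s,\qquad\frac1{b^2}\sum_{i\le sb/c_*}t_i\Rightarrow\mathcal H(s).\tag{7.5}$$
The first convergence is locally uniform in probability. The limit $\mathcal H$ is the stable subordinator with Lévy tail $\sigma^{-1}\sqrt{2/(\pi x)}$, which is the first-passage process of $\sigma B$.

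A cut for one target is a cut for every nearer target. So $a_y=P(y\in\{\zeta_0,\zeta_1,\dots\})$ is nonincreasing. The renewal identity $\sum_{k\le y}a_{y-k}P(\zeta>k)=1$ then gives $a_y\le C/\log(y+2)$. If $g$ is the smallest positive number of the form $N-\zeta_i$, then
$$P\Big(g>\frac N{\log^2N}\Big)=\sum_{N/\log^2N<k\le N}a_{N-k}P(\zeta\ge k)=O\Big(\frac{\log\log N}{\log N}\Big).$$
By (7.4), $T_g=o_P(b^2)$, and $|X|=o_P(N)$ until $T_g$.

After $T_g$ the walk crosses the blocks in reverse order, taking the times $t_i$. It never backtracks by more than the longest of these blocks, which is $o_P(N)$ by (7.5). Reversing the increments of a subordinator preserves its law. Hence $(T_{\lfloor sN\rfloor}/b^2)_{s\le1}$ converges to $\mathcal H$ in finite-dimensional distributions.

Take $N\sim\frac12A\sigma\sqrt n\log n$ with $A$ arbitrary, so that $b\sim A\sigma\sqrt n$. Inverting the hitting times gives
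$$\frac{2\max_{k\le nt}X_k}{\sigma\sqrt n\log n}\Rightarrow\sup_{s\le t}B_s$$
in finite-dimensional distributions. The paths are monotone and the limit is continuous, so the convergence is locally uniform. Backtracking is negligible, and (b) follows.

### 7.4 The case $\delta>1$

As the target recedes to $+\infty$, the sets of cuts decrease to a limit set. We have $E\zeta<\infty$ and $P(\zeta=1)>0$. By the renewal theorem, the limit set, together with its blocks of stacks, is the two-sided stationary version of the renewal process.

The walk reaches the first positive column of this set in finite time. From then on it never goes back past a cut it has reached, so $X_n\to+\infty$. The lengths and crossing times $(\ell_i,t_i)$ of the subsequent blocks are i.i.d. copies of $(\zeta,t)$. By Proposition 15,
$$P(\ell_i>n)\sim c_1n^{-\delta},\qquad P(t_i>n)\sim c_2n^{-\delta/2},\qquad c_1,c_2>0.$$

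The rest is classical renewal theory, as in [KM, KZ2]. Let $\mathcal N(n)$ be the number of blocks completed by time $n$. Then $X_n\sim\mathcal N(n)E\zeta$ a.s. Hence $X_n/n\to\mathsf v=E\zeta/Et$, which is positive exactly when $\delta>2$.

For $\delta<2$, $\mathcal N(nt)/n^{\delta/2}$ converges to an inverse stable subordinator. This gives (c).

For $\delta=2$, $\mathcal N(n)\log n/n\to1/c_2$ in probability. Also, $T_n$ is, up to $O_P(1)$, the sum of the first $n/E\zeta+O_P(n^{2/3})$ crossing times. The stable limit theorem gives (d).

For $\delta>2$, we have $\mathcal N(n)/n\to1/Et$ and
$$\mathsf vn-X_n=\sum_{i\le\mathcal N(n)}(\mathsf vt_i-\ell_i)+O_P(1).$$
The summands are centred and nondegenerate. Their right tail is asymptotic to $cx^{-\delta/2}$, and their left tail is $O(x^{-\delta})$. The stable and Gaussian limit theorems, with Anscombe's theorem for the random index, give (e) and (f). ∎
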